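# A short proof of the Erdős–Hajnal bound for graphs of bounded VC-dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sun, Wang and Zeng proved that every $n$-vertex graph of VC-dimension at most $d$ has a clique or stable set of size at least $n^{(Cd)^{-d}}$. We give a proof of about one page, with $C=36$, using only the Sauer–Shelah lemma and linearity of expectation. It needs no regularity lemma and no iterative sparsification. In a separate section, a longer argument improves the exponent to $\Omega(d^{-4})$.

## 1. Introduction

Graphs are finite and simple, and $N(v)$ is the set of neighbours of $v$. A vertex set $A$ is *shattered* if every subset of $A$ equals $N(v)\cap A$ for some vertex $v$. The *VC-dimension* of a graph is the largest size of a shattered set. A *homogeneous set* is a clique or a stable set. Let $\eta_d$ be the supremum of those $\eta$ for which every $n$-vertex graph of VC-dimension at most $d$ has a homogeneous set of size at least $n^\eta$.

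**Previous results.** Fox, Pach and Suk [4] found homogeneous sets of size $e^{(\log n)^{1-o(1)}}$ in such graphs. They conjectured that $\eta_d>0$, a special case of the Erdős–Hajnal conjecture [3]. Nguyen, Scott and Seymour [8] proved this, with $\eta_d\ge 2^{-2^{O(d)}}$. Sun, Wang and Zeng [11] refined their method to obtain $\eta_d\ge (Cd)^{-d}$ for an absolute constant $C$, and showed that $\eta_d\le(1+o(1))/d$. To our knowledge, these are the best previous bounds, and all previous proofs that $\eta_d>0$ for every $d$ follow the method of [8].

**What is new.** Our main contribution is a short proof of the main theorem of [11], at full strength.

**Theorem 1.** *For $d\ge1$, every $n$-vertex graph of VC-dimension at most $d$ has a homogeneous set of size at least $n^{1/(36^d d!)}\ge n^{(36d)^{-d}}$.*

The proofs in [8, 11] start from the ultra-strong regularity lemma [7, 4] and pass to a sparse or dense induced subgraph. They extract complete or anticomplete pairs one at a time, and iterate through ever sparser or denser subgraphs.

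We replace all of this by one choice of sample size. Consider the expected size of the largest subset of smaller dimension in a random sample of vertices. When this quantity is small, the graph has a partition whose cells are rarely split by a vertex. We choose the last sample size at which it is large. The partition from a later sample size then lets us blow up a lower-dimensional subset of our sample. The whole proof is in Section 2.

Section 3 is not needed for Theorem 1. It develops the method further to show that $\eta_d$ is polynomial in $1/d$.

**Theorem 2.** *There is an absolute constant $C$ such that $\eta_d\ge 1/(Cd^4)$ for all $d\ge1$.*

**Ideas from earlier work.** The observation that a vertex splitting many cells forces a simpler pattern among them is from [8]. Its formulation through external VC-dimension is from [11]. Leave-one-out averaging is familiar from learning theory [5, 6]. The final induction on $\alpha\omega$ is standard; see [2].

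## 2. The short proof

A set $A$ is *externally shattered* if every subset of $A$ equals $N(v)\cap A$ for some $v\notin A$. In this section, the *dimension* of a graph is the largest size of an externally shattered set. It is at most the VC-dimension, and it does not increase on passing to induced subgraphs. The graphs of dimension $0$ are exactly the complete and the edgeless graphs.

We use one outside result.

**Sauer–Shelah lemma** [9, 10]. *A family of subsets of an $s$-set that shatters no $(d+1)$-set has at most $\sum_{i\le d}\binom si\le (s+1)^d$ members.*

**Proposition 3.** *Let $d\ge1$, and let $G$ have $n\ge2$ vertices and dimension at most $d$. Then for some $k\ge2$ there are disjoint vertex sets $B_1,\dots,B_k$, each of size at least $n/k^{18d}$, and vertices $x_i\in B_i$, such that:*

- *$G[\{x_1,\dots,x_k\}]$ has dimension at most $d-1$;*
- *for $i\ne j$, all edges between $B_i$ and $B_j$ are present if $x_ix_j$ is an edge, and none is present otherwise.*

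**Proof.** Write $V=V(G)$. All random vertices below are independent and uniform in $V$. For $X\subseteq V$, let $f(X)$ be the largest size of a subset of $X$ inducing a graph of dimension at most $d-1$. Put
$$g(m)=\mathbb E\, f(\{x_1,\dots,x_m\}),$$
where $x_1,\dots,x_m$ are random vertices.

A vertex $w$ *splits* a set $C$ if it has both a neighbour and a non-neighbour in $C\setminus\{w\}$. Given a partition of $V$ into *cells*, let $C(u)$ be the cell containing $u$, and put
$$Z(u)=(C(u)\setminus\{u\})\cup\{w: w\text{ splits }C(u)\}.$$

**Step 1: a partition.** *For every $m\ge2$, there is a partition of $V$ into at most $3m^d$ cells such that, for random $u,w$,*
$$\Pr\big(w\in Z(u)\big)\le \frac{g(m)+1}{m}.$$

For $S\subseteq V$ with $|S|<m$, let $\mathcal P_S$ be the partition in which the vertices of $S$ are singletons and the other vertices are grouped by their neighbourhoods in $S$. By the Sauer–Shelah lemma it has at most $m+m^d\le 2m^d$ cells.

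Take random $x_1,\dots,x_m,w$. Let $S_i=\{x_j:j\ne i\}$, let $C_i$ be the cell of $x_i$ in $\mathcal P_{S_i}$, and let $I=\{i:w\text{ splits }C_i\}$. For $i\in I$, the cell $C_i$ is not a singleton, so it is disjoint from $S_i$. In particular, the vertices $x_i$ with $i\in I$ are distinct.

These vertices induce a graph of dimension at most $d-1$. Indeed, suppose that a $d$-set $A$ is externally shattered in this graph. For each $A'\subseteq A$, choose $i\in I$ with $x_i\notin A$ and $N(x_i)\cap A=A'$. Since $A\subseteq S_i$, every vertex of $C_i$ lies outside $A$ and has neighbourhood $A'$ in $A$. Also $C_i\setminus\{w\}$ contains a neighbour and a non-neighbour of $w$. Hence $w\notin A$, and $A\cup\{w\}$ is externally shattered in $G$, a contradiction.

Thus $\mathbb E|I|\le g(m)$. By symmetry, $w$ splits $C_m$ with probability at most $g(m)/m$. Fix a value $S$ of $S_m$ for which this bound holds conditionally.

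Finally, cut the cells of $\mathcal P_S$ into pieces of size at most $\lceil n/m\rceil$, adding at most $m$ cells. A vertex that splits a piece also splits the original cell, and now $\Pr(w\in C(u)\setminus\{u\})\le1/m$. This completes Step 1.

**Step 2: the sample size.** Let $k$ be the largest integer with
$$g(k^2)\ge k-\tfrac14 .$$
It exists and is at least $2$: we have $g\le n$, and $g(4)\ge 2-n^{-3}$ because graphs on at most two vertices have dimension $0$. By maximality, $g(k^{12})<k^6$. Fix the partition given by Step 1 for $m=k^{12}$. It has at most $3k^{12d}$ cells, and $\Pr(w\in Z(u))\le 2k^{-6}$.

**Step 3: the blow-up.** Take new random vertices $x_1,\dots,x_{k^2}$, and put
$$Z_i=\bigcup_{j\ne i}Z(x_j),\qquad B_i=C(x_i)\setminus Z_i .$$
Call $i$ *bad* if $x_i\in Z_i$ or $|B_i|<n/k^{18d}$.

We have $\Pr(x_i\in Z_i)\le 2k^{-4}$. Next, $Z_i$ does not depend on $x_i$, and the cells divide $V\setminus Z_i$ into at most $3k^{12d}$ pieces. The pieces of size less than $n/k^{18d}$ cover at most $3k^{-6}n$ vertices. So $i$ is bad with probability at most $2k^{-4}+3k^{-6}$, and the expected number of bad indices is at most $2k^{-2}+3k^{-4}<3/4$. Therefore
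$$\mathbb E\big[f(\{x_1,\dots,x_{k^2}\})-\#\{\text{bad indices}\}\big]>k-1 .$$
Hence, in some outcome, there are $k$ indices, none bad, whose vertices are distinct and induce a graph of dimension at most $d-1$. Keep these indices.

Let $i\ne j$ be two of them. Then $x_i\in B_i$ and $x_j\in B_j$. Since $x_i\ne x_j$ and $x_i\notin Z(x_j)$, their cells differ, so $B_i$ and $B_j$ are disjoint. If $u\in B_i$ and $v\in B_j$, then $u$ does not split $C(x_j)$ and $x_j$ does not split $C(x_i)$. Thus
$$uv\in E(G)\iff ux_j\in E(G)\iff x_ix_j\in E(G).\qquad\blacksquare$$

**Proof of Theorem 1.** Put $a_d=36^d d!$. We show by induction on $d$ that every $n$-vertex graph $G$ of dimension at most $d$ has a homogeneous set of size at least $n^{1/a_d}$. This is clear for $d=0$.

For $d\ge1$, it suffices to prove $\alpha(G)\omega(G)\ge n^{2/a_d}$, where $\alpha$ and $\omega$ are the stability and clique numbers. We use induction on $n$, the case $n=1$ being trivial.

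Apply Proposition 3. By induction on $d$, some set $\{x_i:i\in I\}$ with $|I|\ge k^{1/a_{d-1}}$ is homogeneous. If it is stable, then $\alpha(G)\ge\sum_{i\in I}\alpha(G[B_i])$. If it is a clique, the same holds for $\omega$. In either case, induction on $n$ gives
$$\alpha(G)\omega(G)\ge\sum_{i\in I}\alpha(G[B_i])\,\omega(G[B_i])\ge k^{1/a_{d-1}}\Big(\frac{n}{k^{18d}}\Big)^{2/a_d}=n^{2/a_d},$$
since $a_d=36d\,a_{d-1}$. $\blacksquare$

## 3. A further result: a polynomial exponent

The proof above loses a factor $O(d)$ in the exponent at each drop in dimension. To prove Theorem 2, we reduce this factor to $1+O(1/d)$. We build an approximate blow-up of a cograph in small steps. When it can no longer be extended, we make it exact at a small relative cost.

Fix $d\ge2$, which is no loss of generality, and a graph $G$ on $V$ of VC-dimension at most $d$. Put
$$c=100d,\qquad\theta=1+1/d.$$

We use Haussler's packing theorem [5]: if $\mu$ is a probability measure, a family of VC-dimension at most $d$ whose members are at pairwise distance $\mu(F\triangle F')>\delta$, where $0<\delta\le1$, has at most $e(d+1)(2e/\delta)^d$ members. Take a maximal such family of neighbourhoods with $\delta=\varepsilon/2$, and assign each vertex to a nearest member. Since $e(d+1)(4e/\varepsilon)^d\le(64/\varepsilon)^d$, we obtain:

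**(P)** *For every probability measure $\mu$ on $V$ and $0<\varepsilon\le1/2$, there is a partition of $V$ into at most $\varepsilon^{-7d}$ cells such that $\mu(N(u)\triangle N(v))\le\varepsilon$ whenever $u,v$ share a cell.*

A *cograph* is a graph with no induced four-vertex path. We use the standard facts that substituting cographs for the vertices of a cograph gives a cograph, and that a $k$-vertex cograph has a homogeneous set of size at least $\sqrt k$.

### 3.1 Approximate blow-ups

The constructions in this subsection are in the spirit of [3, 4].

A *$(k,b)$-blockade* is a sequence of $k$ disjoint nonempty sets $B_i\subseteq V$, called *blocks*, each of size at least $b$. A *random transversal* consists of independent uniform vertices $x_i\in B_i$. Its *pattern* is the graph on $\{1,\dots,k\}$ in which $ij$ is an edge exactly when $x_ix_j\in E(G)$.

The *error* of a blockade is the probability that this pattern is not a cograph. A *scheme* is a blockade of error at most $1/2$. For $K\ge\max(k,2)$, a scheme is *$K$-sharp* if its pattern equals one fixed cograph $H$ with probability at least $1-K^{-8}$. A pair in $B_i\times B_j$, $i\ne j$, is then *wrong* if its adjacency disagrees with $H$. Deleting blocks preserves both being a scheme and being $K$-sharp.

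**Lemma 4.** *If $K\ge\max(k,2)$, the blocks of any $(k,b)$-scheme have subsets that form a $K$-sharp $(k,bK^{-c})$-scheme.*

**Proof.** Apply (P) with $\varepsilon=K^{-14}$ to the average of the uniform measures on the blocks. Take a random transversal $x$, let $B_i'$ be the part of $B_i$ in the cell of $x_i$, and take a random transversal $y$ of $(B_i')$. The pairs $(x_i,y_i)$ are independent, and $y_i$ is uniform in $B_i$.

If $x_ix_j$ and $y_iy_j$ differ in adjacency, then $x_j\in N(x_i)\triangle N(y_i)$ or $y_i\in N(x_j)\triangle N(y_j)$. Each event has probability at most $k\varepsilon$. So the two patterns differ with probability at most $k^3\varepsilon\le K^{-8}/8$.

By Markov's inequality, this probability conditional on $x$ exceeds $K^{-8}$ for at most $1/8$ of the choices of $x$. The probability that $|B_i'|<K^{-c}|B_i|$ for some $i$ is at most $kK^{98d-c}\le1/8$. Hence some $x$ with a cograph pattern avoids both events. $\blacksquare$

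**Lemma 5.** *Let $(B_1,\dots,B_k)$ be $K$-sharp, and let $q\le K$. Suppose that, for each $i$, every $A\subseteq B_i$ with $|A|\ge|B_i|/2$ contains a $(q,b)$-scheme. Then $\bigcup_i B_i$ contains a $(kq,bK^{-c})$-scheme.*

**Proof.** By Lemma 4, each such $A$ contains a $(q,bK^{-c})$-scheme of error at most $K^{-8}$. By averaging over subsets, we may take its blocks to have size exactly $\lceil bK^{-c}\rceil$. Greedily cover at least half of each $B_i$ by disjoint schemes of this kind.

Choose one of these schemes in each $B_i$, uniformly and independently, and take a random transversal of the resulting $kq$ blocks. Each vertex of $B_i$ is selected with probability at most $2q/|B_i|$. So the expected number of selected wrong pairs between different sets $B_i$ is at most $\binom k2 4q^2K^{-8}\le2K^{-4}$.

If there is no such pair and all $k$ inner patterns are cographs, then the whole pattern is a cograph. The expected error is therefore at most $2K^{-4}+kK^{-8}<1/2$. $\blacksquare$

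**Lemma 6.** *For every integer $\ell\ge0$, every $Y\subseteq V$ with $|Y|\ge2^{3c\ell^2}$ contains a $(2^\ell,2^{-3c\ell^2}|Y|)$-scheme.*

**Proof.** We use induction on $\ell$; the case $\ell=0$ is trivial. Put $K=2^\ell$ and $b=2^{-3c(\ell-1)^2}|Y|$, so that
$$bK^{-2c}/6\ge2^{-3c\ell^2}|Y|\ge1.$$
Induction and Lemma 4 give a $K$-sharp $(2^{\ell-1},bK^{-c})$-scheme. Any set with at least $bK^{-c}/2$ vertices can be halved to give a $(2,bK^{-c}/6)$-scheme. Now apply Lemma 5. $\blacksquare$

### 3.2 The induction

We induct on a dimension that ignores a few adjacencies at each vertex, as for partial concept classes [1].

Suppose that each $u\in X\subseteq V$ has a *mask* $M(u)\subseteq V$. Say that $u$ *sees* $w$ if $w\notin M(u)$. A set $T\subseteq X$ is *visibly shattered* if each of its subsets equals $N(u)\cap T$ for some $u\in X$ that sees all of $T$. Call $X$ *$(h,r)$-simple* if it has masks of size at most $r$ for which no $h$-set is visibly shattered.

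**Proposition 7.** *Put $s_h=3cd^3\theta^{19h}$. Let $h\ge0$ and $L\ge1$ be integers, and let $r\ge1$ be real. Every $(h,r)$-simple set $X$ with $|X|\ge2^{s_hL}r$ contains a $(2^L,r)$-scheme.*

We use induction on $h$. The case $h=0$ is vacuous, since only the empty set is $(0,r)$-simple. So fix $h\ge1$ and an $(h,r)$-simple set $X$ with its masks, and assume the proposition for $h-1$. Put
$$s=s_{h-1}\ge3cd^3,\qquad t=\theta^2s,\qquad\sigma=\theta^{18}s .$$

Call a blockade $(D_i)$ in $X$ *exact* if there is a cograph $H$ with the following property. Whenever $i\ne j$ and $u\in D_i$ sees $w\in D_j$, we have $uw\in E(G)$ if and only if $ij\in E(H)$.

**Lemma 8.** *Let $\ell\ge d^3$ be an integer. Suppose that $Y\subseteq X$ has size at least $2^{\sigma\ell}r$ and contains a $(2^\ell,2^{-t\ell}|Y|)$-scheme. Then $Y$ contains either*

1. *a $(2^{\ell'},2^{-t\ell'}|Y|)$-scheme for some integer $\ell'$ with $\ell<\ell'\le\theta\ell$; or*
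2. *an exact $(2^{\ell-1},2^{-\sigma(\ell-1)}|Y|)$-blockade.*

**Proof.** Put
$$k=2^\ell,\qquad b=2^{-t\ell}|Y|,\qquad p=\lceil\ell/d^2\rceil,\qquad\varepsilon=2^{-s(p+1)}k^{-4}.$$
Since $\ell\ge d^3$, we have $p+1\le\theta p$ and $p+1\le2\ell/d^2\le\ell/d$. Hence
$$s(p+1)+3c\ell\le(\theta+1/d)sp\le tp,$$
$$t\ell+7ds(p+1)+3c\ell\le(\theta^2+15/d)s\ell\le\theta^{17}s\ell\le\sigma(\ell-1).$$
As $c\ge28d$, these inequalities give
$$b\varepsilon k^{-2c}\ge2^{-t(\ell+p)}|Y|,\qquad b\varepsilon^{7d}k^{-2c}\ge2^{-\sigma(\ell-1)}|Y|\ge r.\tag{1}$$

By Lemma 4, $Y$ contains a $k$-sharp $(k,bk^{-c})$-scheme $(B_i)$. Call a set $A$ *poor* if it contains no $(2^{p+1},4\varepsilon|A|)$-scheme.

Suppose first that $k/2$ of the blocks $B_i$ have no poor subset of size at least $|B_i|/2$. Lemma 5, applied to these blocks, gives a $(2^{\ell+p},b\varepsilon k^{-2c})$-scheme. By (1), this is the first outcome.

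Otherwise, after renumbering, there are poor sets $A_i\subseteq B_i$ with $|A_i|\ge|B_i|/2$ for $1\le i\le k/2$. By (1),
$$\varepsilon|A_i|\ge\varepsilon^{7d}|A_i|/k\ge2^{-\sigma(\ell-1)}|Y|\ge r.\tag{2}$$
Partition each $A_i$ into at most $\varepsilon^{-7d}$ cells, using (P) for the uniform measure on $A_i$.

*Few cells are split.* Say that $w\in X$ *visibly splits* a cell if the cell contains $u_0,u_1$ that both see $w$, with $w\in N(u_1)\setminus N(u_0)$. Fix $w$ and $i$, and let $W$ be the union of the cells of $A_i$ that $w$ visibly splits. For $u\in W$, choose such $u_0,u_1$ in its cell, and give $u$ the new mask
$$M'(u)=\bigcup_{a\in\{0,1\}}\Big(M(u_a)\cup\big(A_i\cap(N(u)\triangle N(u_a))\big)\Big).$$
By (2), this has size at most $4\varepsilon|A_i|$.

If $u$ sees all of a set $T\subseteq W$ under $M'$, then $u_0$ and $u_1$ see all of $T\cup\{w\}$ under $M$. Their neighbourhoods agree with $N(u)$ on $T$ and differ at $w$, so $w\notin T$. Thus if $T$ is visibly shattered in $W$ under $M'$, the larger set $T\cup\{w\}$ is visibly shattered in $X$ under $M$. It follows that $W$ is $(h-1,4\varepsilon|A_i|)$-simple. Since $A_i$ is poor, the induction hypothesis gives
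$$|W|<2^{s(p+1)}\cdot4\varepsilon|A_i|=4k^{-4}|A_i|.\tag{3}$$

*Making the blockade exact.* Take a random transversal $(x_i)$ of $(A_i)$, and let $C_i$ be the cell of $x_i$. For $i\ne j$, let $Z_{ij}$ be the set of $w\in A_j$ such that some $u\in C_i$ sees $w$ and forms a wrong pair with it. If $x_j\in Z_{ij}$, then one of three events occurs:

- $x_i$ does not see $x_j$, which has probability at most $r/|A_j|\le k^{-4}$;
- $x_ix_j$ is wrong, which has probability at most $4k^{-8}\le k^{-4}$;
- $x_j$ visibly splits $C_i$, which has probability at most $4k^{-4}$, by (3).

So $x_j$ lies in $Z_j=\bigcup_{i\ne j}Z_{ij}$ with probability at most $3k^{-3}$.

Put $D_j=C_j\setminus Z_j$. The set $Z_j$ does not depend on $x_j$, and the cells divide $A_j\setminus Z_j$ into at most $\varepsilon^{-7d}$ pieces. Therefore
$$\Pr\big(|D_j|<\varepsilon^{7d}|A_j|/k\big)\le3k^{-3}+1/k<2/k .$$
Some transversal avoids all $k/2$ of these events. The resulting blockade $(D_j)$ is exact by construction, and by (2) it gives the second outcome. $\blacksquare$

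**Proof of Proposition 7.** Put $K=2^L$. We prove the following statement by induction on $m$, for $1\le m\le L$.

> Every $Y\subseteq X$ with $|Y|\ge2^{\sigma m}K^{c+8}r$ contains a $(2^m,K^8r)$-blockade of error at most $4^mK^{-8}$.

Since $\sigma+c+8\le\theta\sigma=s_h$, the case $m=L$, $Y=X$ gives the proposition.

If $Y$ contains a $(2^m,2^{-\sigma m}|Y|)$-scheme, we are done by Lemma 4. Suppose it does not. Then Lemma 6 shows that $m>d^3$, and that $Y$ contains a $(2^\ell,2^{-t\ell}|Y|)$-scheme for $\ell=d^3$. Choose the largest integer $\ell\le m$ for which such a scheme exists, and apply Lemma 8.

In the first outcome, maximality gives $m<\ell'\le\theta m$, so $t\ell'\le\sigma m$. Deleting blocks then gives a $(2^m,2^{-\sigma m}|Y|)$-scheme, contrary to our assumption.

So the second outcome holds. Put $m'=m-\ell+1$, so that $1\le m'<m$. We have an exact blockade with $2^{m-m'}$ blocks, each of size at least $2^{\sigma m'}K^{c+8}r$. Apply the statement for $m'$ inside each block, and combine the results into a $(2^m,K^8r)$-blockade.

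A transversal has a cograph pattern if all its inner patterns are cographs and $x_i$ sees $x_j$ for all $i<j$. Each of the latter conditions fails with probability at most $r/(K^8r)$. So the error is at most
$$2^{m-m'}4^{m'}K^{-8}+\binom{2^m}{2}K^{-8}\le4^mK^{-8}.\qquad\blacksquare$$

**Proof of Theorem 2.** With empty masks, $V$ is $(d+1,1)$-simple. Put $a=s_{d+1}\le300e^{29}d^4$, and assume $n=|V|\ge2$. If $n<2^a$, any two vertices form a homogeneous set of size at least $n^{1/a}$.

Otherwise, apply Proposition 7 with $r=1$ and $L=\lfloor(\log_2n)/a\rfloor$. Some transversal of the resulting scheme induces a cograph on $2^L\ge n^{1/(2a)}$ vertices. This cograph has a homogeneous set of size at least $n^{1/(4a)}$. $\blacksquare$

## References

1. N. Alon, S. Hanneke, R. Holzman and S. Moran, A theory of PAC learnability of partial concept classes, *Proc. FOCS* 2021.
2. M. Chudnovsky, A. Scott, P. Seymour and S. Spirkl, Erdős–Hajnal for graphs with no 5-hole, *Proc. London Math. Soc.* 126 (2023), 997–1014.
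3. P. Erdős and A. Hajnal, Ramsey-type theorems, *Discrete Appl. Math.* 25 (1989), 37–52.
4. J. Fox, J. Pach and A. Suk, Erdős–Hajnal conjecture for graphs with bounded VC-dimension, *Discrete Comput. Geom.* 61 (2019), 809–829.
5. D. Haussler, Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik–Chervonenkis dimension, *J. Combin. Theory Ser. A* 69 (1995), 217–232.
6. D. Haussler, N. Littlestone and M. Warmuth, Predicting $\{0,1\}$-functions on randomly drawn points, *Inform. and Comput.* 115 (1994), 248–292.
7. L. Lovász and B. Szegedy, Regularity partitions and the topology of graphons, in *An Irregular Mind*, Bolyai Soc. Math. Stud. 21 (2010), 415–446.
8. T. Nguyen, A. Scott and P. Seymour, Induced subgraph density. VI. Bounded VC-dimension, *Adv. Math.* 482 (2025), 110601.
9. N. Sauer, On the density of families of sets, *J. Combin. Theory Ser. A* 13 (1972), 145–147.
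10. S. Shelah, A combinatorial problem; stability and order for models and theories in infinitary languages, *Pacific J. Math.* 41 (1972), 247–261.
11. S. Sun, Y. Wang and J. Zeng, A single-exponential Erdős–Hajnal bound for graphs of bounded VC-dimension, arXiv:2607.09049 (2026).
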